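\documentclass{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,longtable,booktabs}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cl}{cl}

\title{Birational Solidity of Fano threefold complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a quasismooth Fano 3-fold weighted complete intersection of codimension 2 is birationally solid as soon as one of its degrees exceeds six times its Fano index. This applies to every quasismooth member of 82 of the 125 families, and the constant six is optimal. Among them are 11 of the 21 families whose general member Duarte Guerreiro conjectured to be solid. For the other ten we prove that every quasismooth member is irrational. No Sarkisov link is used. Instead we show that if one fibre of a smooth family of rationally connected 3-folds is birational to a conic bundle or a del Pezzo fibration, then the zero-cycles of all fibres are constrained at the prime 7. One degeneration to characteristic 7 therefore proves the solidity of a whole family, special members included.
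\end{abstract}

\tableofcontents

\section{Introduction}

The Minimal Model Program turns a rationally connected 3-fold into a Fano 3-fold of Picard rank 1, a del Pezzo fibration or a conic bundle. A basic problem of birational classification is to decide which Fano 3-folds are unavoidable, in the sense that they have no model of the other two kinds.

\begin{Def}[{\cite{AO}}]
A Fano variety of Picard rank 1 is \textbf{birationally solid} if it is not birational to a Mori fibre space over a base of positive dimension.
\end{Def}

Birationally rigid varieties are solid, and solid varieties are irrational. The established way to prove solidity is to find all Sarkisov links from $X$, then all links from the resulting models, and so on. The new models usually have non-quotient singularities, and special members of a family may have extra links. Progress has therefore been made a few families at a time.

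The main testing ground is the list of quasismooth Fano 3-fold weighted complete intersections, surveyed in \cite{DGO}. For hypersurfaces the solid members are classified \cite{CPR,CP,ACP,OkSolid}. In codimension 2 there are 85 families of index 1, numbered as in \cite[16.7]{IF}, and 40 of higher index, numbered $86,\dots,125$ as in \cite{DG}. Our starting point is the following.

\begin{Thm}\label{thm:known}
Consider quasismooth Fano 3-fold weighted complete intersections of codimension 2.
\begin{enumerate}
\item \textup{(\cite{OkI,AZ}, \cite[Theorem 1.7]{OkK})} All members of the families $8$, $14$, $20$, $24$, $31$, $37$, $45$, $47$, $51$, $59$, $60$, $64$, $71$, $75$, $76$, $78$, $84$, $85$ are birationally rigid.
\item \textup{(\cite{OkII,OkIII})} All members of $14$ further families of index $1$, and general members of $21$ more, are solid.
\item \textup{(\cite{DG})} No member of index at least $2$ is birationally rigid, and a solid one must belong to one of the $21$ families
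\[
I_S=\{92,\dots,102\}\cup\{104,\dots,111\}\cup\{115,117\}.
\]
\end{enumerate}
\end{Thm}

Duarte Guerreiro conjectured that a general member of each family in $I_S$ is solid, and hence irrational \cite[Conjecture 1.8]{DG}. Okada has proved this for family 100 \cite{Ok100}.

\section*{Main results}

\begin{Thm}\label{thm:main}
Let $X=X_{d_1,d_2}\subset\PP(a_0,\dots,a_5)$, with $d_1\le d_2$, be a quasismooth Fano 3-fold of index $\iota_X$. If $d_2>6\iota_X$, then $X$ is birationally solid.
\end{Thm}

The inequality holds for the 71 families $15,\dots,85$ of index 1 and for the 11 families $97,100,102,104,\dots,111$ in $I_S$. It cannot be weakened, since family 103 has $d_2=6\iota_X$ and its members are birational to del Pezzo fibrations \cite{DG}.

We do not decide the solidity of the remaining ten families in $I_S$, but we obtain the following.

\begin{Thm}\label{thm:ten}
Let $X$ be a quasismooth member of one of the families $92$, $93$, $94$, $95$, $96$, $98$, $99$, $101$, $115$, $117$. Then $X$ is not birational to a conic bundle. Outside family $92$, it is not birational to a del Pezzo fibration of degree at least $2$ either.
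\end{Thm}

\begin{Cor}
Every quasismooth member of every family in $I_S$ is irrational.
\end{Cor}

Both theorems come from a statement about arbitrary families of 3-folds.

\begin{Def}
Let $X$ be a projective variety with function field $K$ and generic point $\eta\in X(K)$, and let $p$ be a prime. We say that $X$ is \textbf{$p$-decomposable} if there are an integer $N$ prime to $p$ and a closed subset $\Gamma\subset X$ of dimension at most $1$ such that $N\eta$ is rationally equivalent on $X_K$ to a zero-cycle supported on $\Gamma_K$.
\end{Def}

\begin{Thm}\label{thm:def}
Let $\mathcal X\to B$ be a smooth projective family of rationally connected 3-folds over a connected complex variety, and let $p$ be a prime. Suppose that one fibre is birational to
\begin{enumerate}
\item a conic bundle, and $p\ge3$; or
\item a del Pezzo fibration of degree at least $2$, and $p\ge5$; or
\item a del Pezzo fibration of any degree, and $p\ge7$, $p\ne31$.
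\end{enumerate}
Then every fibre is $p$-decomposable.
\end{Thm}

Degeneration arguments usually say something only about very general members. By Theorem \ref{thm:def}, one fibre that is not $7$-decomposable excludes conic bundles and del Pezzo fibrations on all fibres.

The proof builds on several earlier ideas. Quantum cohomology was used to obstruct rationality in \cite{KKPY}. We share with that work the use of Iritani's blowup theorem \cite{Ir}, but we use it to approximate Gromov--Witten invariants $p$-adically. Lemma \ref{lem:int} is inspired by the integer-valued invariants of Fukaya--Ono and Bai--Xu \cite{FO,BX}, and its proof uses MacPherson's graph construction. Differential forms on inseparable covers are due to Koll\'ar \cite{KoH}. Totaro \cite{To} combined them with Voisin's specialisation method \cite{VoU}, and Chatzistamatiakis and Levine \cite{CL} applied them to torsion orders. The device of making the obstruction vanish on the boundary follows Schreieder \cite{Sch}.

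\paragraph{Structure of the paper.} Sections \ref{sect:not} and \ref{sect:pre} contain notation and two tools. Theorem \ref{thm:def} is then proved in three steps. A fibration gives a Gromov--Witten invariant that is not divisible by $p$ (Section \ref{sect:ns}). Such an invariant can be moved to a blowup of any other fibre, although the centres of the original blowups need not deform (Section \ref{sect:move}). It then forces $p$-decomposability (Section \ref{sect:cyc}). Section \ref{sect:excl} excludes $p$-decomposability by a condition on five monomials, and the Big Table lists these monomials for each family.

\section{Notation}\label{sect:not}

We work over $\CC$ unless stated otherwise. Fano 3-folds are terminal and $\QQ$-factorial. Weighted complete intersections are well formed and are not intersections with linear cones.

For a smooth projective rationally connected 3-fold $Y$, put $L(Y)=H_2(Y,\ZZ)/\text{torsion}$, viewed also as a lattice in $H^4(Y,\QQ)$. A basis of $L(Y)$, the dual basis of $H^2$, and the classes $1$ and $\pt$ form a basis of the even cohomology $H(Y)$. We always use such bases. Genus zero Gromov--Witten invariants in a class $b\in L(Y)$ are written $\langle\cdots\rangle_b$, and the Novikov monomial $Q^b$ has degree $-K_Y\cdot b$. We consider the condition
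\begin{equation}
\langle\pt,\gamma\rangle_b\notin p\ZZ_{(p)}\quad\text{for some } b,\gamma\in L(Y). \tag{$*_p$}
\end{equation}
For dimension reasons, such a class has $-K_Y\cdot b=3$.

Let $\widetilde Y\to Y$ be the blowup of a point or a smooth connected curve $Z$. Then $L(\widetilde Y)=L(Y)\oplus\ZZ e$, where $e$ is the class of a line in a nontrivial fibre. The \textbf{numerical data} of the blowup are the coefficients of the cubic form on $H^2(Y)$ and, when $Z$ is a curve, the coordinates of $[Z]$ and the integer $n=\deg N_{Z/Y}$. The cubic form of $\widetilde Y$ is polynomial in these data.

\section{Preliminaries}\label{sect:pre}

\subsection{Curves in a given congruence class}

\begin{Lem}\label{lem:curves}
Let $Y$ be a smooth projective rationally connected 3-fold. Then $L(Y)$ is generated by smooth very free rational curves. Moreover, fix $\gamma\in L(Y)$, integers $N\ge1$ and $g\ge0$, a nef and big divisor $h$, a smooth curve $Z\subset Y$ and a finite set $\Sigma\subset Z$. Then there are smooth connected curves $C$ of genus $g$, with $h\cdot C$ arbitrarily large, such that $[C]\equiv\gamma\pmod N$ and $C\cap Z=\Sigma$ as schemes.
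\end{Lem}

\begin{proof}
The group $L(Y)$ is generated by curves \cite{VoH}, hence by rational curves \cite{TZ}. Attaching very free teeth to a rational curve and smoothing \cite[II.7]{KoR} shows that it is generated by very free curves. A general such curve is embedded \cite[II.3.14]{KoR}.

By \cite[IV.3.9]{KoR} there is a rational curve $R$ through $\Sigma$ on which $T_Y$ is as positive as we like. After a general deformation fixing $\Sigma$, it is embedded and $R\cap Z=\Sigma$. Attach to $R$ first $g$ general sufficiently free rational curves, each at two points, and then further general very free curves, each at one point. By the first assertion, the latter can be chosen so that the resulting nodal curve $C_0$ has class $\gamma$ modulo $N$ and has large degree. Its arithmetic genus is $g$ and $C_0\cap Z=\Sigma$. Restriction to the components gives $H^1(C_0,T_Y|_{C_0}(-\Sigma))=0$. So $C_0$ has a smoothing that fixes $\Sigma$.
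\end{proof}

\subsection{Gromov--Witten invariants of a blowup}

The fundamental solution $M_Y(\tau)$, for $\tau\in H(Y)$, is the endomorphism of $H(Y)$ defined by
\[
(M_Y(\tau)\gamma,\gamma')=(\gamma,\gamma')+\sum_{(b,l)\ne(0,0)}\frac{Q^b}{l!}\Big\langle\gamma,\underbrace{\tau,\dots,\tau}_{l},\frac{\gamma'}{\hbar-\psi}\Big\rangle_b .
\]
Expand the matrix entries of $M_Y(\tau)-e^{\tau/\hbar}$ in $\hbar^{-1}$ and in the coordinates of $\tau$, and call the coefficients $\Phi_\nu(Y)$. Each is a series in $Q$ without constant term. It is homogeneous of a degree $|\nu|$ that depends only on the index $\nu$. Since $\overline M_{0,0}(Y,b)$ has virtual dimension $-K_Y\cdot b$, we have $\Phi_\nu(Y)=0$ when $|\nu|<0$. \emph{From now on we use only indices with $|\nu|\ge0$.}

For a blowup $\widetilde Y\to Y$ with centre $Z$, put $q=Q^e$. Put $\sigma=Q^{[Z]-ne}$ if $Z$ is a rational curve, and $\sigma=0$ otherwise. In the first case $\sigma$ has degree $2$.

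\begin{Prop}\label{prop:blowup}
Fix the rank of $L(Y)$, the dimension of $Z$ and, for a curve, the parity of $n$. There are universal polynomials $P^\nu_{j,\nu_1,\dots,\nu_s}$ in the numerical data, with rational coefficients, such that
\begin{equation}\label{eq:blowup}
\Phi_\nu(\widetilde Y)=\sum_{j,s\ge0}\ \sum_{\nu_1,\dots,\nu_s}P^\nu_{j,\nu_1,\dots,\nu_s}\;\sigma^j\,\Phi_{\nu_1}(Y)\cdots\Phi_{\nu_s}(Y)\,q^k .
\end{equation}
Here $k\in\ZZ$ is determined by homogeneity. There is no term with $j=s=k=0$, and there are only finitely many terms with given $\nu,j,s,k$.
\end{Prop}

\begin{proof}
We read this off from Iritani's reconstruction theorem \cite[Theorem 5.18 and \S5.8]{Ir}, reviewed in \cite{IrN}. On even cohomology it says the following. Let $c$ be the codimension of $Z$. There are explicit homogeneous elements $\tau^\circ$ and $\varsigma^\circ_1,\dots,\varsigma^\circ_{c-1}$, and an explicit homogeneous isomorphism
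\[
\Psi^\circ\colon H(\widetilde Y)\to H(Y)\oplus H(Z)^{\oplus(c-1)}
\]
over $\CC[\hbar]((q^{-1/4}))$ that respects the Poincar\'e pairings. Put
\[
M=e^{-\tau^\circ/\hbar}M_Y(\tau^\circ+\tau)\ \oplus\ \bigoplus_l e^{-\varsigma_l^\circ/\hbar}M_Z(\varsigma_l^\circ+\varsigma_l),
\]
with $\sigma$ as the Novikov variable of $Z$. Take the Birkhoff factorisation $(\Psi^\circ)^{-1}M\Psi^\circ=M_-M_+$, where $M_-=\mathrm{id}+O(\hbar^{-1})$ and $M_+$ has no negative powers of $\hbar$. Define new coordinates $\tilde\tau$ by $M_-1=1+\tilde\tau/\hbar+O(\hbar^{-2})$. Then
\[
M_{\widetilde Y}(\tilde\tau)=M_0M_-,
\]
where $M_0$ is the part of $M_{\widetilde Y}(0)$ coming from the multiples of $e$.

The formulas for $\tau^\circ$, $\varsigma_l^\circ$ and $\Psi^\circ$ in \cite[\S5.8.1]{Ir} involve only cup products, restriction to $Z$, push-forward from $Z$ and the Chern classes of $N_{Z/Y}$. So their coefficients are polynomials in the numerical data. The same holds for $(\Psi^\circ)^{-1}$, which is the adjoint of $\Psi^\circ(-\hbar)$. It also holds for $M_0$, whose entries are integrals over spaces of stable maps to the fibres of $\PP(N_{Z/Y})\to Z$. For $Z=\PP^1$, the $H^2$-part of $\varsigma_1^\circ$ enters the quantum terms of $M_Z$ through a factor $(-1)^n$ in front of $\sigma$. This is why the parity of $n$ is fixed.

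Now run the construction with $\sigma$ and the $\Phi_\nu(Y)$ as indeterminates. The factorisation is computed order by order, using ring operations and truncation in $\hbar$. The linear part of $(\tau,\varsigma)\mapsto\tilde\tau$ is multiplication by $\Psi^\circ(1)$ followed by $(\Psi^\circ)^{-1}$, both taken at $\hbar=0$. There the $H^0$-components of $\Psi^\circ(1)$ are fixed nonzero monomials in $q$, so the inverse change of variables also has polynomial coefficients. This gives \eqref{eq:blowup}.

The class $\tau^\circ$ is pushed forward from $Z$, so every insertion of it raises $|\nu|$. For given $|\nu|$ and given order in $\tau$, homogeneity bounds the power of $\hbar^{-1}$. This proves the finiteness statement. Terms with a fractional power of $q$, and the term with $j=s=k=0$, do not occur on the left and can be dropped. Finally, all invariants are rational, so we may apply a $\QQ$-linear projection $\CC\to\QQ$ to the coefficients of the polynomials.
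\end{proof}

\section{Non-solid 3-folds}\label{sect:ns}

\begin{Prop}\label{prop:ns}
Let $X$ be a rationally connected 3-fold and $p$ a prime satisfying one of the three conditions of Theorem \ref{thm:def}. There is a smooth projective model $W$ of $X$ such that every smooth projective $Y$ with a birational morphism to $W$ satisfies $(*_p)$.
\end{Prop}

\begin{proof}
We first construct a fibration $W\to\PP^1$ with general fibre a rational surface $F$. We also choose a set $\mathcal B$ of classes on $F$ such that $\sum_{b\in\mathcal B}\langle\pt,\pt\rangle^F_b$ is prime to $p$. We use the invariants of blowups of $\PP^2$ computed in \cite{GP}, together with deformation invariance. Recall that a smooth projective geometrically rational surface over $\CC(\PP^1)$ has a rational point \cite[IV.6]{KoR}.

\emph{Del Pezzo fibrations.} By blowing up rational points of the generic fibre, we can arrange that $K_F^2=1$. If the degree is at least $2$, we can instead arrange that $K_F^2=2$. Let $\mathcal B$ be the set of classes with $-K_F\cdot b=3$. Grouping the classes by self-intersection, the sum is
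\begin{align*}
576+56\cdot12&=1248=2^5\cdot3\cdot13 &&\text{if }K_F^2=2,\\
17280+6720\cdot12+2160\cdot96+240\cdot576+2880&=446400=2^6\cdot3^2\cdot5^2\cdot31&&\text{if }K_F^2=1.
\end{align*}
In cases 2 and 3 of the theorem, one of the available numbers is prime to $p$.

\emph{Conic bundles.} The base is rational. So we can choose $W\to\PP^1\times\PP^1$ such that a general fibre $F$ of the first projection is a conic bundle over the second factor, with fibre class $f$ and with $l$ singular fibres, each a pair of lines. After blowing up a rational point of the generic fibre if necessary, $l\ge1$. Then $F$ deforms to a blowup of $\mathbb F_1$ with exceptional classes $E_1,\dots,E_l$. Let $\mathcal B$ be given by $-K_F\cdot b=3$ and $f\cdot b=1$. A class with nonzero invariant meets $E_i$ and $f-E_i$ nonnegatively. Those in $\mathcal B$ are therefore
\[
\ell+af-\sum_{i\in J}E_i,\qquad |J|=2a,
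\]
where $\ell$ is the class of a line in $\PP^2$. Each has invariant $1$, so the sum is $2^{l-1}$.

\emph{Conclusion.} Let $F'\to F$ be the corresponding fibre of $Y$. The divisor $K_{F'/F}$ is a sum of exceptional classes, and a class with nonzero two-point invariant meets each of them nonnegatively. Such a class is thus pulled back from $F$ exactly when it is orthogonal to $K_{F'/F}$, and in that case its invariant is the same as on $F$.

Let $\gamma$ be the class of a section of $Y\to\PP^1$. The normal bundle of $F'$ is trivial, so for $b\in L(Y)$ with $F'\cdot b=0$ we have
\[
\langle\pt,\gamma\rangle^Y_b=\sum_{b'\mapsto b}\langle\pt,\pt\rangle^{F'}_{b'} .
\]
Sum this over all $b$ with $F'\cdot b=K_{Y/W}\cdot b=0$ and $-K_Y\cdot b=3$. In the conic bundle case, require also that $b$ has degree $1$ over the second factor. The result is the sum over $\mathcal B$ computed above. Hence some term is not in $p\ZZ_{(p)}$.
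\end{proof}

\section{Moving a resolution to another fibre}\label{sect:move}

Let $Y=Y_r\to\dots\to Y_0=X$ be a sequence of blowups with smooth connected centres $Z_i\subset Y_{i-1}$. Call it \textbf{prepared} if each rational curve $Z_i$ is immediately preceded by a curve $Z_{i-1}$ of positive genus whose exceptional divisor is disjoint from $Z_i$. Any sequence is dominated by a prepared one. Indeed, before each rational centre we may insert the blowup of a general complete intersection curve of high degree, which misses the images of all later centres.

\begin{Prop}\label{prop:move}
Let $X$ and $X'$ be two fibres of the family in Theorem \ref{thm:def}, and let $Y\to X$ be a prepared sequence. If $Y$ satisfies $(*_p)$, then so does some iterated blowup $Y'$ of $X'$.
\end{Prop}

We shall replace each $Z_i$ by a curve with $p$-adically close numerical data. A rational centre contributes its own variable $\sigma$ to \eqref{eq:blowup}, and this variable moves when the class of the centre changes. The auxiliary curves of positive genus allow us to isolate its contribution.

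\begin{proof}
Parallel transport identifies the lattices, canonical classes, cubic forms and series $\Phi_\nu$ of $X$ and $X'$. Let $\Lambda_0\subset L(X)$ be the monoid generated by the classes that occur in these series. They are effective on both $X$ and $X'$. Write $e_i$ and $n_i$ for the class $e$ and the integer $n$ of the $i$th blowup.

\paragraph{Step 1: A universal series.} Take independent variables $\sigma_i$ of degree $2$ and $q_i$ of degree $\operatorname{codim}Z_i-1$. Consider monomials
\[
\mu=Q^\beta\prod_{i=1}^r\sigma_i^{j_i}q_i^{k_i},\qquad\beta\in\Lambda_0,\quad j_i\ge0,\quad k_i\in\ZZ,
\]
where $j_i=0$ unless $Z_i$ is a rational curve. Let $\mu_{\le i}$ be obtained from $\mu$ by deleting the variables of index greater than $i$. Let $\Lambda$ be the monoid of those $\mu$ for which
\begin{equation}\label{eq:pos}
\deg\mu_{\le i}\ge0\qquad\text{for }0\le i\le r .
\end{equation}
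The data $\beta$, $j_i$ and $\deg\mu_{\le i}$ embed $\Lambda$ in $\Lambda_0\times\mathbb N^{2r}$. So an element of $\Lambda$ has only finitely many factorisations.

Start from the $\Phi_\nu(X)$ and apply \eqref{eq:blowup} $r$ times, using $\sigma_i$ and $q_i$ at the $i$th step. Only indices of nonnegative degree are used, so we obtain well-defined series
\[
\sum_{\mu\in\Lambda}c_{\nu,\mu}\,\mu .
\]
Each $c_{\nu,\mu}$ is the value of a polynomial, with rational coefficients, in the $n_i$ and the coordinates of the $[Z_i]$. This polynomial depends only on the invariants of $X$, on the types of the centres (point, rational curve or other curve) and on the parities of the $n_i$.

\paragraph{Step 2: Specialisation.} Define a degree-preserving map $\cl\colon\Lambda\to L(Y)$ by
\[
\cl(\mu)=\beta+\sum_ij_i([Z_i]-n_ie_i)+\sum_ik_ie_i .
\]
We claim that its fibres are finite. Fix $b=\cl(\mu)$. Pushing forward to $X$ and intersecting with an ample divisor bounds $\beta$, and bounds $j_i$ for every $Z_i$ that is not contracted in $X$.

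Suppose inductively that $\mu_{\le l-1}$ is bounded, and that $j_i$ is bounded for every $i\ge l$ such that $Z_i$ is not contracted in $Y_{l-1}$. This includes $i=l$. Up to a bounded quantity, the $e_l$-coordinate of $b$ is $k_l+\sum j_i\epsilon_i$. The sum is over the $Z_i$ with $i>l$ that are contracted in $Y_{l-1}$, and $\epsilon_ie_l$ is the push-forward of $[Z_i]$ to $Y_l$. We have $\epsilon_i\ge0$, and $\epsilon_i>0$ unless $Z_i$ is contracted in $Y_l$. Also $k_l$ is bounded below by \eqref{eq:pos}. Hence $k_l$ is bounded, and so is $j_i$ whenever $\epsilon_i>0$. The claim follows by induction.

By Proposition \ref{prop:blowup}, the coefficient of $Q^b$ in $\Phi_\nu(Y)$ is therefore the finite sum
\begin{equation}\label{eq:sum}
\sum_{\cl(\mu)=b}c_{\nu,\mu}.
\end{equation}
In $(*_p)$ we may take $\gamma$ to be a basis vector, so that $\sum_b\langle\pt,\gamma\rangle_bQ^b$ is one of the $\Phi_\nu(Y)$. For this $\nu$ there is $\mu^0\in\Lambda$ with $c_{\nu,\mu^0}\notin p\ZZ_{(p)}$. Polynomials are $p$-adically continuous. So there is an even integer $N$ such that $c_{\nu,\mu^0}\notin p\ZZ_{(p)}$ remains true when the $[Z_i]$ and $n_i$ are changed by multiples of $N$.

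\paragraph{Step 3: The new centres.} We build $Y'_r\to\dots\to Y'_0=X'$ with centres $Z_i'$ of the same dimension and genus as $Z_i$, and with $[Z_i']\equiv[Z_i]\pmod N$. The lattices and canonical classes of $Y_i$ and $Y_i'$ are then identified, and $n_i'\equiv n_i\pmod N$ by adjunction. Let $h$ be the pull-back of an ample divisor on $X'$, and let $\cl'$ be the map of Step 2 for the new sequence. For rational centres we require in addition that
\begin{equation}\label{eq:ineq}
h\cdot Z_i'>h\cdot\cl'(\mu^0_{\le i-1})\qquad\text{and}\qquad K_{Y'_{i-1}}\cdot Z_i'>\deg\mu^0_{\le i-1}.
\end{equation}

Points are chosen arbitrarily. A curve of positive genus that does not precede a rational centre is chosen by Lemma \ref{lem:curves}. If $Z_i$ is rational, we choose $Z'_{i-1}$ and $Z_i'$ together. The right-hand sides of \eqref{eq:ineq} do not depend on $Z'_{i-1}$, because $\sigma_{i-1}$ does not occur. By Lemma \ref{lem:curves}, take a smooth rational curve $C\subset Y'_{i-2}$ with $[C]\equiv[Z_i]\pmod N$ and with $h\cdot C$ large. By the same lemma, take $Z'_{i-1}$ of the required genus and congruence class, meeting $C$ in exactly $m$ reduced points, where $m$ is a large multiple of $N$. Let $Z_i'$ be the strict transform of $C$. Then
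\[
[Z_i']=[C]-me_{i-1}\qquad\text{and}\qquad K_{Y'_{i-1}}\cdot Z_i'=K_{Y'_{i-2}}\cdot C+m,
\]
so all the requirements hold.

\paragraph{Step 4: Only one term survives.} We show that $\cl'(\mu)=\cl'(\mu^0)$ with $\mu\in\Lambda$ implies $\mu=\mu^0$. This is clear if $j_i=j_i^0$ for all $i$. Otherwise let $i$ be the largest index with $j_i\ne j_i^0$. Cancel the terms $j_l[Z_l']$ with $l>i$ and push forward to $Y'_{i-1}$. We get
\[
\cl'(\mu_{\le i-1})=\cl'(\mu^0_{\le i-1})+(j_i^0-j_i)[Z_i'] .
\]
If $j_i>j_i^0$, the first inequality in \eqref{eq:ineq} gives $h\cdot\cl'(\mu_{\le i-1})<0$. This is impossible, as $h$ is nef and vanishes on every $e_l$. If $j_i<j_i^0$, the second inequality gives $\deg\mu_{\le i-1}<0$, contrary to \eqref{eq:pos}.

So for $Y'=Y'_r$ and $b=\cl'(\mu^0)$, the sum \eqref{eq:sum} has a single term. By the choice of $N$, this term is not in $p\ZZ_{(p)}$.
\end{proof}

\section{From invariants to zero-cycles}\label{sect:cyc}

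\begin{Prop}\label{prop:cyc}
A smooth projective rationally connected 3-fold $Y$ satisfying $(*_p)$ is $p$-decomposable.
\end{Prop}

The difficulty is that a virtual class has rational coefficients. We must show that automorphisms of stable maps produce no denominators.

\subsection{An integrality criterion}

Stacks in this subsection are separated Deligne--Mumford quotient stacks of finite type over a field of characteristic zero, with quasi-projective coarse spaces. For a finite group $G$, let $\cU^G$ be the stack of points $x$ of $\cU$ together with an injection $G\to\operatorname{Aut}(x)$. It is finite over $\cU$, and it is smooth if $\cU$ is. A vector bundle $E$ on $\cU$ has an invariant subbundle $E^G$ on $\cU^G$, and a section $s$ of $E$ takes values in it. We write $e(E,s)$ for the localised top Chern class \cite[\S14.1]{Fu}. A rational Chow class on a stack is \textbf{integral} if its push-forward to the coarse space $M$ lies in the image of $\CH_*(M)\to\CH_*(M)_\QQ$.

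\begin{Lem}\label{lem:int}
Let $\cU$ be smooth and connected with trivial generic stabiliser. Let $s$ be a section of a vector bundle $E$, with zero locus $\cM$. Suppose that $e(E^G,s)\cap[\cU^G]=0$ in $\CH_*(\cM^G)_\QQ$ for every $G\ne1$. Then $e(E,s)\cap[\cU]\in\CH_*(\cM)_\QQ$ is integral.
\end{Lem}

\begin{proof}
Let $\pi\colon\cU\to U$ be the coarse space, and let $U^\circ$ be the locus of trivial stabilisers. Choose a projective birational morphism $U'\to U$ that is an isomorphism over $U^\circ$ and on which the pull-back of $\pi_*E$, modulo torsion, is a vector bundle $E'$. The section $s$ gives a section $s'$ of $E'$. Let $\cU'$ be the closure of $U^\circ$ in $\cU\times_UU'$.

On $\cU'$ the map $\pi^*\pi_*E\to E$ induces $\varphi\colon E'\to E$ with $\varphi(s')=s$. Over a geometric point $x$ of $\cU$, the image of $\varphi$ is $E_x^{\operatorname{Aut}(x)}$. The zero locus of $s'$ maps into $M$. So $e(E',s')\cap[U']$ pushes forward to a cycle on $M$ with integer coefficients. We prove that this cycle represents the given class.

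We use the graph construction \cite[\S18.1]{Fu}. Let $\mathcal W\subset\operatorname{Gr}(\operatorname{rk}E,E'\oplus E)\times\PP^1$ be the closure of the family of subspaces
\[
\{(t_0v,t_1\varphi(v)):v\in E'\},\qquad t_0\ne0,
\]
and let $\mathcal S$ be the tautological bundle. Then $\tilde s=(t_0s',t_1s)$ is a section of $\mathcal S\otimes\mathcal O_{\PP^1}(1)$ whose zero locus lies over $\cM$. The fibre of $\mathcal W$ at $t_1=0$ is $\cU'$, and on it $(\mathcal S,\tilde s)=(E',s')$. The fibre at $t_0=0$ is a cycle $[\cU']+\sum m_j[\mathcal V_j]$. On its first component $(\mathcal S,\tilde s)=(E,s)$, and the $\mathcal V_j$ lie over $\cU\setminus U^\circ$. The two fibres are rationally equivalent. So it suffices to show that each $e(\mathcal S,\tilde s)\cap[\mathcal V_j]$ pushes forward to zero on $\cM$.

Let $G\ne1$ be the generic stabiliser of the image of $\mathcal V_j$ in $\cU$. Replace $\mathcal V_j$ by an integral finite cover $\mathcal V$ that maps to $\cU^G$. Along $t_0=0$, the bundle $\mathcal S$ contains $0\oplus\varphi(E')$. Hence it contains $0\oplus E^G$ at the generic point of $\mathcal V$, and therefore on all of $\mathcal V$. Since $\tilde s=(0,s)$ there, we have
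\[
e(\mathcal S,\tilde s)\cap[\mathcal V]=e(E^G,s)\cap\big(c_{\mathrm{top}}(\mathcal S/E^G)\cap[\mathcal V]\big).
\]
Its push-forward to $\cM^G$ is $e(E^G,s)\cap a$ for some $a\in\CH_*(\cU^G)_\QQ$. As $\cU^G$ is smooth, $a=c\cap[\cU^G]$ for an operational class $c$. The push-forward is then $c\cap\big(e(E^G,s)\cap[\cU^G]\big)=0$.
\end{proof}

\subsection{Stable maps through the generic point}

By Lemma \ref{lem:curves}, we may assume that the class $\gamma$ in $(*_p)$ is that of a smooth curve $\Gamma$. Let $K=\CC(Y)$ and let $\eta\in Y(K)$ be the generic point. Let $\cM_b$ be the derived stack of two-pointed genus zero stable maps to $Y_K$ of class $b$ that send the first marking to $\eta$ and the second into $\Gamma$. It is quasi-smooth in the sense of derived geometry, that is, its cotangent complex has amplitude $[-1,0]$. Its virtual dimension is $-K_Y\cdot b-3=0$, and its virtual class has degree $\langle\pt,\gamma\rangle_b$. We define $\cM_b^G$ as above, as an open substack of the derived mapping stack from $BG$.

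\begin{Lem}\label{lem:van}
For every finite group $G\ne1$, the virtual class of $\cM_b^G$ is zero with rational coefficients.
\end{Lem}

\begin{proof}
We may work over $\overline K$. Virtual pull-back along a quasi-smooth morphism preserves virtual classes \cite{Ma,Kh}. So it is enough to map a finite \'etale cover of each connected component of $\cM_b^G$, by a quasi-smooth morphism, to a quasi-smooth Deligne--Mumford stack of negative virtual dimension.

Let $\mathfrak M^G$ be the smooth Artin stack of two-pointed genus zero prestable curves $C$ with a faithful $G$-action that fixes the markings. An invariant map $f\colon C\to Y$ is the same as a map $\bar f$ from the prestable curve $\overline C=C/G$, and
\[
R\Gamma(C,f^*T_Y)^G=R\Gamma(\overline C,\bar f^*T_Y).
\]
Thus $\cM_b^G$ is open in the derived stack over $\mathfrak M^G$ of maps $\overline C\to Y$ satisfying the two incidence conditions.

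Fix a connected component of $\mathfrak M^G$. The nodes of its generic quotient curve persist in all fibres. After a finite \'etale cover, they divide the universal quotient into subcurves $\overline C_v$, over each of which $C\to\overline C$ has a constant degree $m_v$. On a connected component of the stack of maps, the classes $b_v=\bar f_*[\overline C_v]$ are constant and $b=\sum m_vb_v$. There is a vertex $v_0$ with $b_{v_0}\ne0$ and $m_{v_0}\ge2$. Otherwise $G$ would act trivially on every non-contracted component, and hence on $C$ by stability.

Three operations define quasi-smooth morphisms between these derived stacks of maps: forgetting the cover $C\to\overline C$, stabilising, and restricting to a subcurve while forgetting markings. Indeed, a morphism between smooth stacks of curves is quasi-smooth, and restriction to a subcurve is surjective on $H^1(\bar f^*T_Y)$. Put $\bar b=\sum b_v$. There are three cases.
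\begin{itemize}
\item Some $-K_Y\cdot b_v$ is negative. We map to $\overline M_{0,0}(Y,b_v)$, whose virtual dimension is $-K_Y\cdot b_v$.
\item All $-K_Y\cdot b_v$ are nonnegative and $-K_Y\cdot\bar b<3$. We map to $\cM_{\bar b}$.
\item All $-K_Y\cdot b_v$ are nonnegative and $-K_Y\cdot\bar b=3$. Then $K_Y\cdot b_{v_0}=0$, so some other vertex has a nonzero class. A persistent node therefore splits $\overline C$ into two parts of nonzero class. We map to the corresponding fibre product over $Y$ of two spaces of stable maps, with the incidence conditions imposed. This is a virtual boundary divisor of $\cM_{\bar b}$, and its virtual dimension is $-1$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cyc}]
We first show that $[\cM_b]^{\mathrm{vir}}$ is integral. An embedding $Y\subset\PP^l$ gives a closed immersion of $\cM_b$ in $\mathcal A=\overline M_{0,2}(\PP^l_K,d)$. This stack is smooth with trivial generic stabiliser. Pull everything back along a Jouanolou torsor over the coarse space of $\mathcal A$, that is, a torsor under a vector bundle with affine total space. This preserves the integral Chow groups of coarse spaces, up to a shift in dimension. So we may assume that the coarse spaces are affine. Vector bundles are then projective objects.

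The derived conormal bundle $\mathcal N$ of $\cM_b$ is now a direct summand of the restriction of a vector bundle $F$ on $\mathcal A$. Let $\mathcal G\to\mathcal A$ be the smooth affine bundle of idempotent endomorphisms of $F$ of rank $\operatorname{rk}\mathcal N$. The splitting lifts $\cM_b$ to $\mathcal G$. Its conormal bundle there is $\mathcal N\oplus\Omega_{\mathcal G/\mathcal A}|_{\cM_b}$, which extends to a bundle $E^\vee$ on $\mathcal G$. Lift the map from $E^\vee$ to the conormal bundle to a map into the derived ideal of $\cM_b$. We obtain a section $s$ of $E$ whose derived zero locus, in a neighbourhood $\cU$ of $\cM_b$, is $\cM_b$. Then $\cM_b^G$ is the derived zero locus of $s$ as a section of $E^G$ on $\cU^G$. Lemmas \ref{lem:van} and \ref{lem:int} show that the virtual class is integral.

Hence
\[
\langle\pt,\gamma\rangle_b=\sum_i a_i[K_i:K],\qquad a_i\in\ZZ,
\]
where the $K_i$ are residue fields of closed points of the coarse space of the original stack $\cM_b$. One of these fields, say $K'$, has degree prime to $p$ over $K$. It corresponds to a stable map over $\overline K$ that is isomorphic to all its conjugates over $K'$.

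Consider the chain of components joining the two markings. The image of each non-contracted link is Galois invariant. So are the images of the two ends of the link in the normalisation of that image. This normalisation is therefore $\PP^1_{K'}$, and the two ends are $K'$-points. It follows that $\eta$ is rationally equivalent on $Y_{K'}$ to a point of $\Gamma(K')$. Pushing forward to $Y_K$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:def}]
Let $X$ be the given fibre and $X'$ any other. Take $W$ as in Proposition \ref{prop:ns}, and resolve $X\dashrightarrow W$ by a prepared sequence $Y\to X$. Then $Y$ satisfies $(*_p)$. By Propositions \ref{prop:move} and \ref{prop:cyc}, some blowup of $X'$ is $p$-decomposable. Pushing the relation forward shows that $X'$ is too.
\end{proof}

\section{Exclusion}\label{sect:excl}

Consider a family of Fano 3-folds $X_{d_1,d_2}$ of index $\iota$, with coordinates $w,x,y,z,t,\xi$. Assume that $\deg w=\iota$ and that the weights of $x,y,z,t$ have no common factor. Assume also that two of the variables $x,y,z,t$, which we call $u$ and $v$, satisfy $\deg\xi u=d_1$ and $\deg\xi v=d_2$. These are the numerical conditions for a linear singular point in the sense of \cite{DG}. By adjunction,
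\begin{equation}\label{eq:D}
D:=\deg xyzt=d_1+\deg v=d_2+\deg u .
\end{equation}

\begin{Def}\label{def:adm}
Let $M_0,\dots,M_3,m$ be monomials in $x,y,z,t$ that lie in the ideal $(u,v)$, with exponent vectors $\mathbf M_i,\mathbf m\in\ZZ^4$. Suppose that $\deg M_i=D=\deg w^em$, where $e$ is a positive multiple of $p$. The monomials are \textbf{$p$-admissible} if the following hold.
\begin{enumerate}
\item[(A1)] The integer $\delta=|\det(\mathbf M_0,\dots,\mathbf M_3)|/D$ is prime to $p$.
\item[(A2)] There are $\alpha_i>0$ with $\sum\alpha_i\mathbf M_i=\delta\,(1,1,1,1)$. Taking degrees, $\sum\alpha_i=\delta$.
\item[(A3)] There are $\lambda_i\in\mathbb F_p$, at most one of them zero, with $\sum\lambda_i=1$ and $\sum\lambda_i\mathbf M_i=\mathbf m$ in $\mathbb F_p^4$.
\end{enumerate}
\end{Def}

\subsection{A differential form}

Fix $p$-admissible monomials and work over $k=\overline{\mathbb F}_p$. Let $T$ be the three-dimensional torus whose characters are the Laurent monomials of degree $0$ in $x,y,z,t$. Choose a Laurent monomial $\rho$ of degree $\iota$ in these variables, and put
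\[
\chi_i=\frac{M_i}{\rho^em},\qquad\chi=\frac{xyzt}{\rho^em},\qquad s=\chi_0+\dots+\chi_3,\qquad U=\big((w/\rho)^e+s=0\big)\subset\mathbb A^1\times T .
\]

The ratios $\chi_j/\chi_i$ generate a subgroup of index $\delta$ in the character group. By (A1), the map $\pi=(\chi_0:\dots:\chi_3)$ is a finite \'etale cover of the big torus of $\PP^3$. For each $i$, the three forms $d\log(\chi_j/\chi_i)$ with $j\ne i$ are a basis of the invariant 1-forms on $T$. In particular $s$ has a nonempty reduced zero locus, so $U$ is integral by Eisenstein's criterion.

Put $\theta_i=d\log(\chi_i/\chi_0)$ and $\ell_i=\chi_i-\lambda_is$. By (A3), and because $p\mid e$, we have $\sum\lambda_i\,d\log\chi_i=0$. Hence
\[
ds=\ell_1\theta_1+\ell_2\theta_2+\ell_3\theta_3 .
\]
The linear forms $\ell_1,\ell_2,\ell_3$ cut out the point $\lambda=(\lambda_0:\dots:\lambda_3)\in\PP^3$. Let $U^\circ\subset U$ be the complement of the preimage of $\lambda$. It is smooth, and the only relation between $d(w/\rho),\theta_1,\theta_2,\theta_3$ on it is $ds=0$. Therefore
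\begin{equation}\label{eq:omega}
\omega=\chi\,\frac{\theta_2\wedge\theta_3}{\ell_1}=\chi\,\frac{\theta_3\wedge\theta_1}{\ell_2}=\chi\,\frac{\theta_1\wedge\theta_2}{\ell_3}
\end{equation}
is a nonzero regular 2-form on $U^\circ$. By \cite{CoP}, there is a smooth projective compactification $V$ of $U^\circ$ whose boundary is a simple normal crossings divisor.

\begin{Lem}\label{lem:form}
The form $\omega$ is regular on $V$, and it restricts to zero on every component $E$ of $V\setminus U^\circ$.
\end{Lem}

\begin{proof}
Let $\varpi$ be a local equation of $E$. For a rational form, let $\ord$ be the largest $a$ such that the form lies in $\varpi^a\Omega^\bullet_V(\log E)$ at the generic point of $E$. For a function $f$ we have $\ord d\log f\ge0$ and $\ord df\ge\ord f$. It suffices to prove that $\ord\omega>0$.

Choose $i$ with $\ord\chi_i$ minimal. By (A2) we have $\chi^\delta=\prod\chi_j^{\alpha_j}$. So $a=\ord(\chi/\chi_i)$ is nonnegative, and it is zero only if the centre of $E$ on $\PP^3$ meets the big torus. Put $c=\min_{1\le j\le3}\ord(\ell_j/\chi_i)$, and use the expression in \eqref{eq:omega} whose denominator attains this minimum.

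Suppose that the centre of $E$ is not the point $\lambda$. Then $c=0$. Since $U$ is finite over the big torus and $E$ has no centre on $U^\circ$, we have $a>0$. Thus $\ord\omega\ge a>0$.

Suppose that the centre is $\lambda$. Then $c>0$ and $\lambda_i\ne0$. Each function $\chi_j/\chi_i-\lambda_j/\lambda_i$ has order at least $c$. So $\ord d\log(\chi_j/\chi_i)\ge c$ whenever $\lambda_j\ne0$. If no $\lambda_j$ vanishes, every invariant 2-form has order at least $2c$, and $\ord\omega\ge c>0$. If one $\lambda_j$ vanishes, two of the three basic 1-forms still have order at least $c$. Every invariant 2-form then has order at least $c$, and $\ord\omega\ge a>0$.
\end{proof}

\subsection{Exclusion of fibrations}

\begin{Prop}\label{prop:excl}
A family with $p$-admissible monomials has a complex quasismooth member that is not $p$-decomposable.
\end{Prop}

\begin{proof}
Write $w^em+\sum M_i=vf_0-ug_0$, where $f_0,g_0\in k[w,x,y,z,t]$ have degrees $d_1,d_2$. Eliminating $\xi$ shows that the open subset $xyzt\ne0$ of the scheme
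\[
\xi u+f_0=\xi v+g_0=0
\]
is isomorphic to $U$. The lifts of this pair of equations to the Witt ring $R=W(k)$ are Zariski dense in the space of all pairs. So we can choose a lift $\mathcal X/R$ whose geometric generic fibre $X$ is quasismooth. We regard $X$ as a complex variety through an isomorphism $\overline{\operatorname{Frac}R}\cong\CC$.

Suppose that $X$ is $p$-decomposable. After a finite extension of $R$, the set $\Gamma$ and the rational equivalence are defined over $\operatorname{Frac}R$. The scheme $\mathcal X$ is smooth over $R$ along $U^\circ$, so its local ring at the generic point of $U^\circ$ is a discrete valuation ring. Specialise the relation over this ring \cite[\S20.3]{Fu}, restrict it to $U^\circ$, and take closures in $V\times V$. We obtain
\[
N\Delta_V=Z_1+Z_2\quad\text{in }\CH_3(V\times V),\qquad p\nmid N .
\]
No component of $Z_1$ dominates the first factor. Every component of $Z_2$ projects, in the second factor, into a curve or into the boundary $V\setminus U^\circ$.

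Let these correspondences act on $H^0(V,\Omega_V^2)$ by pulling back from the second factor and pushing forward to the first; see \cite{CR} and \cite[Lemma 2.2]{To}. The image of $\omega$ under $Z_1$ vanishes on a dense open set, so it is zero. By Lemma \ref{lem:form}, $\omega$ pulls back to zero on a resolution of each component of $Z_2$. Hence $N\omega=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:ten}]
The quasismooth members of a family are parametrised by an open subset $B$ of an affine space. The universal family is the coarse space of a smooth proper family of Deligne--Mumford stacks. It is therefore \'etale locally the product of $B$ with a quotient singularity. Its functorial resolution is a smooth projective family over $B$, and the fibres are rationally connected \cite{KMM}.

Suppose that the family has $p$-admissible monomials. By Proposition \ref{prop:excl}, one member is not $p$-decomposable, and so neither is its resolution. By Theorem \ref{thm:def}, no member is birational to a fibration of a type allowed there for the prime $p$. For $p=3$ this excludes conic bundles. For $p=5$ it also excludes del Pezzo fibrations of degree at least $2$. For $p=7$ it excludes all conic bundles and all del Pezzo fibrations.

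Of the 82 families with $d_2>6\iota_X$, sixteen are birationally rigid by Theorem \ref{thm:known}. The Big Table gives $7$-admissible monomials for the other 66. It also gives $3$-admissible monomials for family 92, and $5$-admissible monomials for the other nine families of Theorem \ref{thm:ten}.
\end{proof}

\section{The Big Table}

The table is read as follows.
\begin{itemize}
\item The second column lists the weights of $x,y,z,t$, whose sum is $D$. The weight of $w$ is $\iota$. It is $1$ for the families up to 85, it is $3$ for families 115 and 117, and it is $2$ otherwise.
\item The third column gives $u,v$. When two pairs appear, they belong to the two families of the row, in order. Together with \eqref{eq:D}, this determines $d_1$, $d_2$ and $\deg\xi=d_1-\deg u$.
\item The remaining columns give the data of Definition \ref{def:adm}. Here $e=(D-\deg m)/\iota$ and $\delta=\sum\alpha_i$.
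\end{itemize}
For example, family 97 is $X_{10,14}\subset\PP(1,2,2,5,7,9)$, and its row describes the polynomial
\[
w^7x+xt^2+z^3+y^5z+x^6yt .
\]
The determinant has absolute value $165=11D$. We have $5\mathbf M_0+3\mathbf M_1+2\mathbf M_2+\mathbf M_3=(11,11,11,11)$, and $5\mathbf M_0+4\mathbf M_1+2\mathbf M_2+4\mathbf M_3=(29,14,14,14)\equiv\mathbf m\pmod7$.

{\small
\begin{longtable}{lllllll}
\toprule
Family & Weights & $u,v$ & $M_0,M_1,M_2,M_3$ & $m$ & $\alpha$ & $\lambda$\\
\midrule
\endhead
\multicolumn{7}{l}{$p=7$}\\
\midrule
15 & 1,2,2,3 & $x,y$ & $yt^2,yz^3,y^4,x^5t$ & $x$ & 6,5,1,3 & 2,0,3,3\\
16 & 1,2,3,3 & $y,z$ & $zt^2,y^3t,z^3,x^6z$ & $y$ & 4,4,2,2 & 1,5,2,0\\
17 & 1,1,3,4 & $x,z$ & $xt^2,z^3,y^6z,x^6z$ & $xy$ & 12,6,4,2 & 0,3,6,6\\
18 & 1,2,3,3 & $x,z$ & $zt^2,y^3z,z^3,x^6t$ & $x^2$ & 5,4,1,2 & 1,0,2,5\\
19 & 1,2,3,4 & $y,t$ & $yt^2,z^2t,y^5,x^6t$ & $xy$ & 2,6,2,2 & 4,0,5,6\\
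21 & 1,2,3,4 & $x,t$ & $yt^2,y^3t,xz^3,x^6t$ & $xy$ & 3,2,3,1 & 6,3,0,6\\
22, 25 & 1,2,3,4 & $y,z$; $x,y$ & $yt^2,y^3t,xz^3,x^6y^2$ & $xy$ & 4,1,3,1 & 5,4,0,6\\
23 & 1,2,3,5 & $x,t$ & $xt^2,z^2t,y^3t,x^9y$ & $xz$ & 1,5,3,1 & 2,4,6,3\\
26, 30 & 1,3,4,5 & $z,t$; $y,t$ & $yt^2,z^2t,y^3z,x^6yz$ & $xt$ & 2,2,1,1 & 3,2,4,6\\
27 & 2,3,3,4 & $y,t$ & $t^3,yz^3,y^4,x^4t$ & $xy$ & 3,4,2,3 & 4,0,2,2\\
28, 32 & 1,2,3,5 & $x,z$; $x,y$ & $xt^2,yz^3,y^4z,x^6t$ & $xz$ & 5,3,2,1 & 5,1,5,4\\
29 & 1,2,4,5 & $y,z$ & $yt^2,z^3,y^4z,x^{10}y$ & $xz$ & 10,6,2,2 & 0,6,4,5\\
33, 40 & 1,3,4,5 & $y,z$; $x,y$ & $yt^2,xz^3,y^3z,x^9z$ & $y^2$ & 6,3,2,1 & 0,3,3,2\\
34 & 2,2,3,5 & $x,z$ & $xt^2,z^4,xy^5,x^6$ & $yz$ & 10,5,4,1 & 0,2,3,3\\
35, 39 & 2,3,4,5 & $z,t$; $y,z$ & $zt^2,y^3t,xz^3,x^5z$ & $yz$ & 2,2,1,1 & 1,5,6,3\\
36 & 1,3,4,5 & $x,t$ & $yt^2,z^2t,xy^4,x^9z$ & $xt$ & 3,5,2,1 & 2,4,3,6\\
38, 43 & 2,3,4,5 & $x,t$; $x,z$ & $zt^2,xy^4,xz^3,x^5z$ & $xt$ & 4,2,1,1 & 4,0,3,1\\
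41 & 1,3,5,6 & $y,z$ & $yt^2,z^3,y^3t,x^{10}z$ & $yz$ & 4,3,2,1 & 4,5,6,0\\
42 & 1,4,5,6 & $y,t$ & $yt^2,z^2t,y^4,x^{12}y$ & $yz$ & 3,6,2,1 & 5,4,6,0\\
44 & 2,3,5,7 & $z,t$ & $yt^2,z^2t,y^4z,x^5t$ & $yt$ & 1,2,1,1 & 3,2,3,0\\
46 & 3,3,4,5 & $x,t$ & $t^3,xz^3,xy^4,x^5$ & $yt$ & 4,4,3,1 & 5,0,2,1\\
48, 61 & 1,4,5,6 & $y,z$; $x,y$ & $yt^2,xz^3,y^4,x^{12}y$ & $yz$ & 9,6,2,1 & 0,5,4,6\\
49, 97 & 1,2,5,7 & $x,z$ & $xt^2,z^3,y^5z,x^6yt$ & $x$ & 5,3,2,1 & 5,4,2,4\\
50, 102 & 2,3,5,7 & $y,t$ & $yt^2,z^2t,y^4z,x^5t$ & $y$ & 1,2,1,1 & 5,4,6,0\\
52, 65 & 2,3,5,7 & $x,t$; $x,y$ & $yt^2,xz^3,xy^5,x^5t$ & $yt$ & 4,3,1,1 & 6,0,6,3\\
53, 62 & 3,4,5,6 & $z,t$; $x,t$ & $t^3,xz^3,y^3t,x^4t$ & $zt$ & 1,2,2,1 & 6,5,0,4\\
54, 100 & 1,3,4,7 & $x,y$ & $xt^2,yz^3,y^5,x^5yt$ & $x$ & 4,3,1,1 & 3,0,4,1\\
55 & 1,4,6,7 & $y,z$ & $yt^2,z^3,y^3z,x^{12}z$ & $yt$ & 6,3,2,1 & 4,5,6,0\\
56 & 2,3,4,7 & $x,z$ & $xt^2,y^4z,z^4,x^6z$ & $xt$ & 6,3,2,1 & 4,0,1,3\\
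57, 105 & 2,3,5,7 & $y,z$ & $yt^2,z^2t,y^4z,x^6z$ & $y$ & 2,2,1,1 & 5,4,6,0\\
58, 107 & 3,4,5,7 & $z,t$ & $zt^2,y^3t,x^4t,yz^3$ & $z$ & 1,1,1,1 & 3,1,0,4\\
63, 67 & 3,4,5,7 & $y,t$; $y,z$ & $zt^2,y^3t,x^5y,yz^3$ & $zt$ & 2,1,1,1 & 2,4,0,2\\
66 & 2,5,6,7 & $y,z$ & $zt^2,y^4,xz^3,x^5y^2$ & $zt$ & 3,1,1,1 & 4,2,6,3\\
68 & 3,5,6,7 & $z,t$ & $t^3,y^3z,xz^3,x^5z$ & $t^2$ & 2,2,1,1 & 3,0,1,4\\
69, 104 & 1,5,7,8 & $y,z$ & $yt^2,z^3,xy^4,x^{16}y$ & $z$ & 9,6,2,1 & 0,5,6,4\\
70, 108 & 3,4,5,7 & $x,z$ & $zt^2,xy^4,x^4t,yz^3$ & $z$ & 2,1,1,1 & 5,5,4,1\\
72 & 2,3,5,8 & $x,y$ & $xt^2,yz^3,y^6,x^5t$ & $yt$ & 4,3,1,1 & 6,0,6,3\\
73 & 3,4,5,8 & $y,z$ & $yt^2,z^4,y^5,x^5z$ & $zt$ & 5,2,1,2 & 4,2,2,0\\
74, 106 & 2,3,7,9 & $y,z$ & $yt^2,z^3,y^4t,x^9y$ & $z$ & 4,3,1,1 & 4,5,6,0\\
77 & 1,6,8,9 & $y,z$ & $yt^2,z^3,y^4,x^{18}y$ & $zt$ & 9,6,2,1 & 4,5,6,0\\
79 & 4,5,6,9 & $x,z$ & $zt^2,xy^4,z^4,x^6$ & $x^2t$ & 4,2,1,1 & 4,0,6,5\\
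80, 110 & 4,5,7,9 & $y,z$ & $zt^2,y^5,xz^3,x^5y$ & $xz$ & 3,1,1,1 & 0,1,5,2\\
81, 111 & 5,6,7,9 & $z,t$ & $t^3,y^3t,yz^3,x^4z$ & $yz$ & 1,1,1,1 & 2,1,5,0\\
82, 109 & 2,5,9,11 & $y,z$ & $yt^2,z^3,xy^5,x^{11}y$ & $x^2z$ & 6,4,1,1 & 0,5,1,2\\
83 & 3,4,7,10 & $x,y$ & $yt^2,xz^3,y^6,x^8$ & $xyt$ & 6,4,1,1 & 4,0,3,1\\
\midrule
\multicolumn{7}{l}{$p=5$}\\
\midrule
93 & 1,2,3,5 & $x,t$ & $xt^2,z^2t,y^3t,x^8z$ & $x$ & 1,4,3,1 & 2,1,0,3\\
94 & 1,2,3,5 & $x,z$ & $xt^2,yz^3,y^4z,x^8z$ & $x$ & 8,4,3,1 & 0,2,2,2\\
95 & 1,3,4,5 & $y,t$ & $yt^2,z^2t,y^3z,x^6yz$ & $y$ & 2,2,1,1 & 2,1,3,0\\
96 & 1,3,4,5 & $x,t$ & $yt^2,z^2t,xy^4,x^9z$ & $x^3$ & 3,5,2,1 & 4,2,4,1\\
98 & 1,3,4,5 & $x,y$ & $yt^2,xz^3,y^3z,x^9z$ & $y$ & 6,3,2,1 & 0,2,2,2\\
99 & 1,3,5,6 & $y,z$ & $yt^2,z^3,y^3t,x^{12}y$ & $z$ & 5,4,2,1 & 1,2,3,0\\
101 & 2,3,5,7 & $z,t$ & $yt^2,z^2t,y^4z,x^6z$ & $t$ & 2,2,1,1 & 4,3,4,0\\
115 & 1,4,5,6 & $x,y$ & $yt^2,xz^3,y^4,x^6yt$ & $x$ & 4,3,1,1 & 2,0,3,1\\
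117 & 3,4,5,7 & $y,t$ & $zt^2,y^3t,x^4t,yz^3$ & $y$ & 1,1,1,1 & 3,4,0,4\\
\midrule
\multicolumn{7}{l}{$p=3$}\\
\midrule
92 & 1,2,3,3 & $x,z$ & $zt^2,z^3,xy^4,x^6t$ & $z$ & 7,3,4,2 & 1,2,0,1\\
\bottomrule
\end{longtable}}

\end{document}
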